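\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\kb}{\bar{k}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GamL}{\Gamma\mathrm{L}}
\newcommand{\AGL}{\mathrm{AGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\N}{\mathbf{N}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{con}[thm]{Construction}
\newtheorem{question}[thm]{Question}

\subjclass[2020]{11T06, 12F10, 20B15, 05C25}
\keywords{Exceptional polynomial, monodromy group, affine group, orbital digraph, fixity}

\begin{document}

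\title{Exceptional polynomials with affine monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the indecomposable exceptional polynomials over a finite field whose degree is a power of the characteristic. This was the remaining case of the classification of exceptional polynomials. More generally, we find all polynomials of such degree whose monodromy group is primitive of affine type.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\F_q$ be a finite field of characteristic $p$. A polynomial $f\in\F_q[X]$ is \emph{exceptional} if it permutes infinitely many finite extensions of $\F_q$. Over any field $k$, a polynomial of degree at least $2$ is \emph{indecomposable} if it is not a composition of polynomials in $k[X]$ of smaller degree, and $f$ is \emph{equivalent over $k$} to $g$ if $f=\ell_1\circ g\circ\ell_2$ for some $\ell_1,\ell_2\in k[X]$ of degree $1$. A composition is exceptional precisely when all its factors are, so it suffices to understand the indecomposable exceptional polynomials up to equivalence.

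We call $f\in k[X]$ \emph{separable} if $f'\ne0$. In that case, with $t$ transcendental over an algebraic closure $\kb$ of $k$, its \emph{arithmetic} and \emph{geometric monodromy groups} are
\[A=\Gal\bigl(f(X)-t\,/\,k(t)\bigr)\quad\hbox{and}\quad G=\Gal\bigl(f(X)-t\,/\,\kb(t)\bigr)\,,\]
viewed as permutation groups on the roots of $f(X)-t$.

The study of exceptional polynomials goes back to the 1896 thesis of L.~E.~Dickson \cite{Dickson} (see \cite{Zieve} for a survey). In 1993, M.~D.~Fried, R.~Guralnick and J.~Saxl \cite{FGS} used the classification of finite simple groups to divide the separable indecomposable ones into three classes. In the first, the degree is a prime different from $p$, and one finds only monomials and Dickson polynomials (see \cite{MullerSchur}). In the second, $p\in\{2,3\}$ and the socle of $A$ is $\PSL_2(p^e)$. Examples were found in \cite{CohenMatthews,LenstraZieve,Muller}, and this class was completely determined by R.~Guralnick, J.~Rosenberg and M.~Zieve in \cite{GRZ,GZ}. The polynomials in the third class are of the following kind.

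\begin{de}
\label{de:affine}
A separable polynomial over a field of characteristic $p$ is of \emph{affine type} if its degree $n>1$ is a power of $p$, and $A$ is primitive with a regular elementary abelian normal subgroup $V$.
\end{de}

For this class, the group theory of \cite{FGS} produces no list of possible point stabilizers, and the following question was left open.

\begin{question}
\label{q}
Which polynomials of affine type are exceptional?
\end{question}

The classical examples are the additive polynomials and the subadditive polynomials of S.~D.~Cohen \cite{Cohen90}. A second family, with dihedral point stabilizers, was discovered by R.~Guralnick and P.~M\"uller \cite{GM}. Their paper, together with later work with Zieve described in \cite[Section~1]{GRZ}, answers Question~\ref{q} under the additional hypothesis that the fixed field of $V$ has genus zero. To our knowledge, this is the strongest earlier result. The expectation that there are no further examples is recorded in \cite{GRZ}.

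Here we answer Question~\ref{q} in full and confirm that expectation. Our plan has a parallel in the work of M.~Barbieri and P.~Poto\v{c}nik \cite{BP} on the \emph{fixity} of a digraph, that is, the maximum number of fixed vertices of a nonidentity automorphism. They handle a primitive group by showing that it has the same orbital digraphs as a more transparent group, recognising those digraphs, and counting the fixed points of their automorphisms. For us, the transparent group is the inertia group at infinity. In the critical case, the digraphs turn out to be cyclotomic, and their fixity is so small that the Riemann--Hurwitz formula leaves a single possibility.

The polynomials that occur are built as follows. We write $D_j$ for the \emph{Dickson polynomial}, which is defined by $D_j(Y+Z,YZ)=Y^j+Z^j$.

\begin{con}
\label{con}
Let $k$ be a field of characteristic $p$.
\begin{enumerate}[$(a)$]
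\item Let $c$ be a positive integer coprime to $p$. Let $L=\sum_i a_iX^{p^i}\in k[X]$ be monic of degree $n>1$, with $a_0\ne0$, and suppose that $p^i\equiv1\pmod c$ whenever $a_i\ne0$. The \emph{subadditive polynomial} $S_{L,c}$ is defined by
\[S_{L,c}(X^c)=L(X)^c\,.\]
\item Let $s\ge3$ be a power of $p$, and let $a,b\in k^\times$. The \emph{dihedral polynomial} $Q_{s,a,b}$ is
\[Q_{s,a,b}(X)=X^{s^2}+a^{s+1}X-aX\,D_{s-1}\bigl(X^s+aX+b,\;aX^{s+1}\bigr)\,.\]
\item Let $n=p^m\ge3$, and let $b_0,\ldots,b_{m-1}\in k$ with $b_0\ne0$. We call
\[X^n+\sum_{i=0}^{m-1}b_iX^{n-p^i}\]
a \emph{reversed affine polynomial}.
\end{enumerate}
\end{con}

\begin{remark}
For $c=1$, part $(a)$ gives the monic separable additive polynomials. The smallest instance of $(b)$ occurs in characteristic $3$:
\[Q_{3,a,b}(X)=X^9-aX^7+abX^4-a^3X^3+a^2bX^2+(a^4-ab^2)X\,.\]
We claim no novelty for these families. Part $(b)$ is a normal form for the family originating in \cite{GM}, and $(c)$ is a variant of the familiar equations for linear groups (compare \cite{Abhyankar}). What is new is that there are no others.
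\end{remark}

Our main result reads as follows.

\begin{thm}
\label{thm:main}
Let $f\in\F_q[X]$ be an indecomposable polynomial whose degree is a power of $p$. Then $f$ is exceptional if and only if it is equivalent over $\F_q$ to one of the following:
\begin{enumerate}[$(i)$]
\item the polynomial $X^p$;
\item a subadditive polynomial $S_{L,c}$ with no root in $\F_q^\times$;
\item a dihedral polynomial $Q_{s,a,b}$, where $a$ is not an $(s-1)$-th power in $\F_q$.
\end{enumerate}
\end{thm}

\begin{remark}
The dihedral polynomials are always indecomposable, and Lemma~\ref{lem:sub} says which subadditive polynomials are. Together with the results quoted above, Theorem~\ref{thm:main} thus completes the classification of exceptional polynomials over finite fields.
\end{remark}

\begin{cor}
\label{cor:solv}
If $p\ge5$, then every separable exceptional polynomial over $\F_q$ has a solvable arithmetic monodromy group.
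\end{cor}

Exceptionality plays no role until the last step of the proof. Hence we also obtain the affine case, in degree a power of $p$, of the description of monodromy groups of polynomials undertaken in \cite{GS}.

\begin{thm}
\label{thm:affine}
Let $k$ be a perfect field of characteristic $p$, and let $f\in k[X]$ be indecomposable of degree $n$. Then $f$ is of affine type if and only if it is equivalent over $k$ to a subadditive, a dihedral or a reversed affine polynomial. A point stabilizer in $G$ is then, respectively, cyclic of order $c$, dihedral of order $2(s+1)$, or $\GL_d(r)$ for some $r,d$ with $r^d=n$.
\end{thm}

We determine the groups in Section~\ref{sec:orbitals} and examine the three families in Section~\ref{sec:families}. Section~\ref{sec:proofAffine} contains the proof of Theorem~\ref{thm:affine}, from which Theorem~\ref{thm:main} and Corollary~\ref{cor:solv} are deduced in Section~\ref{sec:proofMain}.

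\section{Basic concepts and notation}
\label{sec:notation}

\subsection{Monodromy groups}
\label{sec:monodromy}
From now on, $k$ is a perfect field of characteristic $p$, and groups act on the right. Let $f\in k[X]$ be separable of degree $n>1$, and let $E$ be the splitting field of $f(X)-t$ over $\kb(t)$. The group $G=\Gal(E/\kb(t))$ is transitive and normal in $A$. By L\"uroth's Theorem, $A$ is primitive if and only if $f$ is indecomposable. We write $E^K$ for the fixed field of $K\le G$.

A place of a field between $\kb(t)$ and $E$ is \emph{infinite} if it is a pole of $t$, and \emph{finite} otherwise. Let $I\le G$ be the inertia group of an infinite place of $E$. It has a normal Sylow $p$-subgroup $P$, and $I/P$ is cyclic. The field $E^K$ has exactly one infinite place if and only if $G=KI$. In particular, as $f$ is a polynomial, $I$ is transitive.

The automorphisms of $E$ over $k(t)$ induce $A$ on the roots, and they permute the infinite places of $E$. Since $G$ is transitive on these places,
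\begin{equation}
\label{eq:frattini}
A=G\,\N_A(I)\,.
\end{equation}

\subsection{Orbital digraphs}
\label{sec:digraphs}
An \emph{orbital digraph} for a permutation group on $\Omega$ is a digraph on $\Omega$ whose arcs form a single orbit of the group on $\Omega\times\Omega$. The orbital digraphs for $G$ correspond to the irreducible factors of $f(Y)-f(X)$ in $\kb[X,Y]$, which we take to be monic in $Y$. The diagonal corresponds to $Y-X$. We use the following standard criterion.

\begin{lem}[see \cite{Cohen70,FGS}]
\label{lem:criterion}
A separable $f\in\F_q[X]$ is exceptional if and only if $Y-X$ is the only one of these factors that lies in $\F_q[X,Y]$.
\end{lem}

For a subgroup $C$ of $\F_n^\times$, the nondiagonal orbital digraphs for $\F_n\rtimes C$ are the \emph{cyclotomic digraphs}, in which $(u,v)$ is an arc when $v-u$ lies in a prescribed coset of $C$. Part $(a)$ of the next theorem describes their common automorphisms, while part $(b)$ covers the case where the only such digraph is complete.

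\begin{thm}
\label{thm:overgroups}
Let $n=p^m$.
\begin{enumerate}[$(a)$]
\item \textup{(R.~McConnel \cite{McConnel})} Let $C$ be a proper subgroup of $\F_n^\times$. If $h\colon\F_n\to\F_n$ satisfies $(u^h-v^h)/(u-v)\in C$ for all $u\ne v$, then $h$ has the form $v\mapsto\gamma v^{p^i}+\beta$ with $\gamma\in C$.
\item \textup{(W.~M.~Kantor \cite{Kantor})} A subgroup of $\GL_m(p)$ containing the Singer subgroup $\F_n^\times$ has a normal subgroup $\GL_d(r)$, embedded naturally, for some $r,d$ with $r^d=n$.
\end{enumerate}
\end{thm}

\subsection{Genus and ramification}
\label{sec:ram}
We need three facts about function fields over $\kb$. For the second and the third, see \cite[Chapter~3]{Stichtenoth}.

First, let $M$ be the $\ell$-adic Tate module of the Jacobian of $E$, tensored with $\bar{\mathbb{Q}}_\ell$, for a prime $\ell\ne p$. This is a representation of $G$ in characteristic zero, and
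\begin{equation}
\label{eq:tate}
\dim M^K=2\,\mathrm{genus}(E^K)\quad\hbox{for all }K\le G\,.
\end{equation}
Comparing genera in this way is a well-known device (see \cite{KaniRosen}). It was applied to monodromy groups in positive characteristic by Guralnick \cite{Guralnick}.

Second, let $N/N_0$ be a Galois extension, and let $\chi\colon\Gal(N/N_0)\to\F_p$ be an isomorphism. Every ramified place has different exponent at least $2(p-1)$, and there is $y\in N$ with $y^g=y+\chi(g)$ for all $g$. If $N_0$ is rational, then $y$ can be chosen so that all poles of $y^p-y$ in $N_0$ have order coprime to $p$. These poles are then the ramified places, and a pole of order $j$ gives different exponent $(p-1)(j+1)$. Note also that, for an element $z$ of any function field over $\kb$,
\begin{equation}
\label{eq:simple}
\hbox{if $z^p-z$ has no multiple pole, then $z\in\kb$.}
\end{equation}

Third, let $W/\kb(t)$ be Galois with group $H$. For $h\in H\setminus\{1\}$, put
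\[\iota(h)=\sum_{\mathfrak p}\mathrm{ord}_{\mathfrak p}\bigl(\pi_{\mathfrak p}^h-\pi_{\mathfrak p}\bigr)\ge0\,,\]
where $\mathfrak p$ runs over the finite places of $W$ fixed by $h$, and $\pi_{\mathfrak p}$ is a uniformizer. Let $J\le H$. By Hilbert's formula, the finite part of the different of $W/W^J$ has degree $\sum_{h\in J\setminus\{1\}}\iota(h)$. By transitivity of the different, the finite part of the different of $W^J/\kb(t)$ therefore has degree
\begin{equation}
\label{eq:different}
\frac1{|J|}\sum_{h\in H\setminus J}\iota(h)\,.
\end{equation}

\section{Orbital digraphs for monodromy groups of affine type}
\label{sec:orbitals}

In this section, $f\in k[X]$ is of affine type and has degree $n=p^m$. As $V$ is the unique minimal normal subgroup of $A$, it lies in $G$. We identify the roots of $f(X)-t$ with $V$, and we let $x$ be the root corresponding to $0$. Then
\[A=V\rtimes A_0\,,\qquad G=V\rtimes H\,,\qquad E^H=\kb(x)\,,\]
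where $A_0\le\GL(V)$ is irreducible and $H$ is normal in $A_0$.

The group $H$ acts on $V^*=\Hom(V,\F_p)$. Each $h\in H$ has the same number of fixed points on $V$ and on $V^*$, and we denote it by $\fix(h)$. For a nonzero $\lambda\in V^*$, put $K_\lambda=V\rtimes H_\lambda$. The map
\[\tilde\lambda\colon K_\lambda\to\F_p\,,\qquad g\mapsto\lambda(0^g)\]
is a surjective homomorphism with kernel $K'_\lambda=\ker(\lambda)\rtimes H_\lambda$. Everything that follows rests on the next lemma.

\begin{lem}
\label{lem:key}
For every nonzero $\lambda\in V^*$, the field $E^{K_\lambda}$ is rational and has exactly one infinite place. The extension $E^{K'_\lambda}/E^{K_\lambda}$ is ramified only at that place, with different exponent $2(p-1)$. If $H_\lambda=1$ for all nonzero $\lambda$, then $E$ is rational.
\end{lem}
\begin{proof}
Fix a nontrivial character $\psi\colon\F_p\to\bar{\mathbb{Q}}_\ell^\times$. We have $M=\bigoplus_{\mu\in V^*}M_\mu$, where $V$ acts on $M_\mu$ through $\psi\circ\mu$, and $h\in H$ maps $M_\mu$ onto $M_{\mu^h}$. Suppose that $H_\mu$ fixes a nonzero vector of $M_\mu$. Its images under a transversal of $H_\mu$ in $H$ lie in distinct summands, so their sum is a nonzero vector fixed by $H$. This contradicts \eqref{eq:tate}, because $E^H$ is rational. Hence
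\begin{equation}
\label{eq:weights}
M_\mu^{H_\mu}=0\quad\hbox{for all }\mu\in V^*\,.
\end{equation}
Since $H_{j\lambda}=H_\lambda$ for $j\in\F_p^\times$, it follows that
\[M^{K'_\lambda}=\bigoplus_{j\in\F_p}M_{j\lambda}^{H_\lambda}=M_0^{H_\lambda}=M^{K_\lambda}\,.\]
Thus $E^{K'_\lambda}$ and $E^{K_\lambda}$ have the same genus, say $g_\lambda$.

Next, we show that \emph{every} infinite place of $E^{K_\lambda}$ ramifies in $E^{K'_\lambda}$. Let $I$ be the inertia group in $G$ of any infinite place of $E$. We must check that $\tilde\lambda$ is nontrivial on $I\cap K_\lambda$. As $I$ is transitive on $V$, the function
\[v\mapsto\sum_{g\in I}\psi\bigl(\lambda(v^g)\bigr)\]
is constant. If $g$ has linear part $h$, then the corresponding summand is $\psi(\lambda(0^g))$ times the character $v\mapsto\psi(\lambda(v^h))$ of $V$. So the coefficient of the nontrivial character $\psi\circ\lambda$ in this function is
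\[\sum_{g\in I\cap K_\lambda}\psi\bigl(\tilde\lambda(g)\bigr)\,.\]
This coefficient must vanish, and so $\tilde\lambda$ is nontrivial on $I\cap K_\lambda$, as required.

By the Riemann--Hurwitz formula, the different of $E^{K'_\lambda}/E^{K_\lambda}$ has degree
\[(2g_\lambda-2)-p(2g_\lambda-2)=2(p-1)(1-g_\lambda)\,.\]
Each ramified place contributes at least $2(p-1)$, and there is at least one. Therefore $g_\lambda=0$ and exactly one place ramifies, which proves the first two assertions.

Finally, if $H_\lambda=1$ for all nonzero $\lambda$, then \eqref{eq:weights} gives $M=M_0=M^{K_\lambda}=0$.
\end{proof}

This allows us to compare $G$ with the inertia group $I$ of an infinite place.

\begin{thm}
\label{thm:orbitals}
We have $I=V\rtimes C$, where $C\le H$ is cyclic of order coprime to $p$ and semiregular on the nonzero vectors of $V$ and of $V^*$. The groups $H$ and $C$ have the same orbits on $V$ and on $V^*$. In particular, $G$ and $I$ have the same orbital digraphs. Moreover, if $C$ is reducible on $V$, then $H=C$.
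\end{thm}
\begin{proof}
Let $C$ be the image of $I$ under the projection $G\to H$. By Lemma~\ref{lem:key}, $G=K_\lambda I$, and hence $H=H_\lambda C$, for all nonzero $\lambda$. So $H$ and $C$ have the same orbits on $V^*$. By the Cauchy--Frobenius Lemma, a linear group has equally many orbits on $V$ and on $V^*$. Thus $H$ and $C$ also have the same orbits on $V$, and consequently the same invariant subspaces.

By Clifford's Theorem, $V$ is completely reducible under $H$, and hence under $C$. The image of $P$ is a normal $p$-subgroup of $C$, so it is trivial, that is, $P\le V$. Since $I$ is transitive, $n$ divides $|P|$. Therefore $P=V$ and $I=V\rtimes C$, with $C$ cyclic of order coprime to $p$.

From \eqref{eq:frattini} we get $A_0=H\,\N_{A_0}(C)$. As $A_0$ is irreducible, we can write
\[V=V_1\oplus\cdots\oplus V_j\,,\]
where the $V_i$ are irreducible under $H$, hence under $C$, and are images of $V_1$ under elements of $\N_{A_0}(C)$. The kernels of $C$ on the $V_i$ have the same order. Since $C$ is cyclic, they coincide, and so they are trivial. The fixed space in $V_i$ of a nonidentity element of $C$ is then a proper $C$-invariant subspace, hence zero. This proves semiregularity on $V\setminus\{0\}$, and thereby on $V^*\setminus\{0\}$.

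Suppose that $j\ge2$, and let $h\in H$. For each nonzero $v\in V$, there is a unique $\gamma(v)\in C$ with $v^h=v^{\gamma(v)}$. For nonzero $u\in V_1$ and $v\in V_2\oplus\cdots\oplus V_j$, comparing the components of $(u+v)^h$ gives
\[\gamma(u)=\gamma(u+v)=\gamma(v)\,.\]
Hence $\gamma$ is constant, and $h\in C$.
\end{proof}

Put $c=|C|$ and $W=E^V$. The extension $W/\kb(t)$ is Galois with group $H$, and its infinite places have inertia groups conjugate to $C$. We use the function $\iota$ of Section~\ref{sec:ram}, and we measure the fixity of $h\in H$ by
\[\rho(h)=\frac{\fix(h)-1}{n-1}\,.\]

\begin{lem}
\label{lem:count}
We have
\[\frac1{|H|}\sum_{h\in H\setminus\{1\}}\iota(h)\bigl(1-\rho(h)\bigr)=1-\frac1c\,.\]
\end{lem}
\begin{proof}
Let $\lambda\in V^*$ be nonzero. The field $W^{H_\lambda}=E^{K_\lambda}$ is rational, it has degree $c$ over $\kb(t)$, and its unique infinite place is tamely ramified. So the finite part of its different has degree $(2c-2)-(c-1)=c-1$. By \eqref{eq:different},
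\[\sum_{h\in H\setminus H_\lambda}\iota(h)=\frac{|H|}{c}(c-1)\,.\]
Now average over the $n-1$ choices of $\lambda$.
\end{proof}

\begin{thm}
\label{thm:groups}
One of the following holds:
\begin{enumerate}[$(i)$]
\item $H=C$;
\item $n=s^2$ with $s\ge3$, $c=s+1$, the group $H$ is dihedral of order $2c$, and $W$ is rational;
\item $c=n-1$ and $H=\GL_d(r)$, where $r^d=n$ and $d\ge2$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume that $H\ne C$. By Theorem~\ref{thm:orbitals}, $C$ is irreducible, so we may take $V=\F_n$ and $C\le\F_n^\times$. We first find $r,d$ with $r^d=n$ such that
\[H\le\GamL_d(r)\quad\hbox{and}\quad C\le H_0:=H\cap\GL_d(r)\,.\]

If $c<n-1$, then $H$ preserves each cyclotomic digraph defined by $C$. By Theorem~\ref{thm:overgroups}~$(a)$, we can take $r=n$ and $d=1$, and then $H_0=C$.

If $c=n-1$, we take $r,d$ from Theorem~\ref{thm:overgroups}~$(b)$. Then $H$ normalises the centre $\F_r^\times$ of $\GL_d(r)$, so $H\le\GamL_d(r)$ and $H_0=\GL_d(r)$. The group $C\cap H_0$ has order at least $(n-1)/m>\sqrt n-1$. Hence it generates the field $\F_n$, and its centraliser in $\GL(V)$ is $C$. It follows that $\F_r^\times\le C$, and so $C\le H_0$.

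Let $e=|H:H_0|$. If $e=1$, we are in case $(iii)$, so suppose that $e\ge2$. Put
\[\Delta_1=\frac1{|H|}\sum_{h\in H\setminus H_0}\iota(h)\,,\qquad\Delta_0=\frac1{|H|}\sum_{h\in H_0\setminus\{1\}}\iota(h)\,.\]
The extension $W^{H_0}/\kb(t)$ has degree $e$, and it is unramified at infinity because $C\le H_0\trianglelefteq H$. If $g_0$ is the genus of $W^{H_0}$, then \eqref{eq:different} and the Riemann--Hurwitz formula give
\[\Delta_1=2+\frac{2g_0-2}{e}\,.\]
Further, $|H|\Delta_0$ is the degree of the finite part of the different of $W/W^{H_0}$. A ramified place of $W^{H_0}$ contributes at least $|H_0|/2$ to it. Thus $\Delta_0=0$ or $\Delta_0\ge1/(2e)$.

We now bound the fixity. Let $h\in H\setminus H_0$ induce an automorphism of $\F_r$ of order $o\ge2$. Fixed vectors of $h$ that are independent over the fixed field of this automorphism remain independent over $\F_r$. Therefore $\fix(h)\le n^{1/o}$, and $n^{1/o}$ is an integer greater than $1$.

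Suppose that $e\ge3$. If $o\ge3$, then $\rho(h)\le1/7$. If $o=2$, then $e\ge4$ and $n\ge16$, so $\rho(h)\le1/5$. As $\Delta_1\ge4/3$, Lemma~\ref{lem:count} yields
\[1>\frac45\,\Delta_1\ge\frac{16}{15}\,,\]
which is absurd.

Hence $e=2$ and $\Delta_1=1+g_0$. Write $n=z^2$. We have $\rho(h)\le1/(z+1)$ for $h\in H\setminus H_0$, and $\rho(h)<1/r\le1/4$ for $h\in H_0\setminus\{1\}$. Since $c\le z^2-1$, Lemma~\ref{lem:count} gives
\[\frac{z}{z+1}\,g_0+\frac34\,\Delta_0\le\frac1{z+1}-\frac1{z^2-1}=\frac{z-2}{z^2-1}<\frac3{16}\,.\]
This forces $g_0=0$ and $\Delta_0=0$. The Riemann--Hurwitz formula for $W/\kb(t)$ becomes
\[2\,\mathrm{genus}(W)-2=|H|\left(-2+\Bigl(1-\frac1c\Bigr)+1\right)=-\frac{|H|}c\,.\]
So $W$ is rational and $|H|=2c$. Thus $H_0=C$, whence $d=1$ and $r=n=s^2$ for a power $s$ of $p$.

The field $W$ has two infinite places, which are fixed by $C$ and interchanged by $H\setminus C$. Write $W=\kb(w)$, with these places at $w=0$ and $w=\infty$. Then $C$ acts by maps $w\mapsto\zeta w$, and $H\setminus C$ acts by maps $w\mapsto\beta/w$, so $H$ is dihedral. An element $h\in H\setminus C$ acts on $V$ as $v\mapsto\gamma v^s$ for some $\gamma\in\F_n^\times$. It inverts $C$, so $c$ divides $s+1$. It also preserves the orbits of $C$, so $\gamma v^{s-1}\in C$ for all $v\ne0$, and thus $c\ge s+1$. Therefore $c=s+1$. If $s\ge3$, we obtain $(ii)$. If $s=2$, then $H=\GL_2(2)$, and we obtain $(iii)$.
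\end{proof}

\section{The bill of fare}
\label{sec:families}

Here we compute the monodromy of the polynomials in Construction~\ref{con}, and we decide which of them are exceptional.

\subsection{Subadditive polynomials}
Let $S=S_{L,c}$. We can write $L(X)=XR(X^c)$, where $R$ is nonconstant with simple nonzero roots. Then
\begin{equation}
\label{eq:subder}
S(X)=XR(X)^c\quad\hbox{and}\quad S'(X)=a_0R(X)^{c-1}\,.
\end{equation}
Let $U\subseteq\kb$ be the additive group of roots of $L$. It is invariant under the group $\mu_c$ of $c$-th roots of unity.

\begin{lem}
\label{lem:sub}
The geometric monodromy group of $S$ is $U\rtimes\mu_c$, and $U$ is normal in the arithmetic monodromy group. The polynomial $S$ is indecomposable if and only if no proper nonzero subgroup of $U$ is invariant under both $\mu_c$ and $\Gal(\kb/k)$. If $k=\F_q$, then $S$ is exceptional if and only if it has no root in $\F_q^\times$.
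\end{lem}
\begin{proof}
Let $z$ be transcendental, and put $t=L(z)^c$. The roots of $S(X)-t$ are the elements $(z+u)^c$ with $u\in U$. The automorphism group of $\kb(z)$ over $k(t)$ is generated by the maps $z\mapsto\zeta z+u$, for $\zeta\in\mu_c$ and $u\in U$, and by $\Gal(\kb/k)$ acting on coefficients. This proves the first two assertions.

The irreducible factors of $S(Y)-S(z^c)$ over $\kb(z^c)$, other than $Y-z^c$, are
\[\prod_{\zeta\in\mu_c}\bigl(Y-(z+\zeta u)^c\bigr)\,,\qquad u\in U\setminus\{0\}\,.\]
They correspond bijectively to the nonzero roots $u^c$ of $S$, compatibly with $\Gal(\kb/k)$. The last assertion follows from Lemma~\ref{lem:criterion}.
\end{proof}

\subsection{Dihedral polynomials}
Since $D_j(\kappa Y,\kappa^2Z)=\kappa^jD_j(Y,Z)$, for $\kappa\in\kb^\times$ we have
\begin{equation}
\label{eq:scale}
Q_{s,a,b}(\kappa X)=\kappa^{s^2}Q_{s,\,a\kappa^{1-s},\,b\kappa^{-s}}(X)\,.
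\end{equation}
In characteristic $p$, we have $D_{s-1}(Y,Z)=Y^{s-1}+Y^{s-3}Z+\cdots$, where the remaining terms are multiples of $Y^{s-1-2j}Z^j$ with $j\ge2$. Substituting, we find
\begin{equation}
\label{eq:expand}
Q_{s,a,b}(X)=X^{s^2}-aX^{s^2-s+1}+abX^{s^2-2s+1}+(\hbox{terms of degree at most }s^2-3s+3)\,.
\end{equation}
Note that $s^2-3s+3<s^2-2s+1$, because $s\ge3$.

For $\alpha\in\kb^\times$, consider the curve in the $(u,v)$-plane given by
\[w_1w_2=\alpha\,,\quad\hbox{where}\quad w_1=u^s-v\quad\hbox{and}\quad w_2=v^s-u\,.\]
It is preserved by the group $V_\alpha$ of translations $(u,v)\mapsto(u+\theta,v+\theta^s)$ with $\theta\in\F_{s^2}$, which fix $w_1$ and $w_2$. It is also preserved by the dihedral group $H_\alpha$ of order $2(s+1)$ generated by $(u,v)\mapsto(v,u)$ and the maps $(u,v)\mapsto(\zeta u,\zeta^{-1}v)$ with $\zeta\in\mu_{s+1}$. These send $(w_1,w_2)$ to $(w_2,w_1)$ and to $(\zeta^{-1}w_1,\zeta w_2)$, respectively. Put
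\[t_\alpha=w_1^{s+1}+w_2^{s+1}+\alpha^s+\alpha\,.\]

\begin{lem}
\label{lem:curve}
The curve is irreducible, and its function field $E_\alpha$ is generated over $\kb(w_1)$ by the solutions of the equations
\begin{equation}
\label{eq:AS}
y^p-y=\theta w_1+\theta^sw_2\,,\qquad\theta\in\F_{s^2}\,.
\end{equation}
The extension $E_\alpha/\kb(t_\alpha)$ is Galois with group $V_\alpha\rtimes H_\alpha$, the fixed field of $H_\alpha$ is $\kb(uv)$, and
\[t_\alpha=Q_{s,1,-\alpha}(uv)\,.\]
\end{lem}
\begin{proof}
Eliminating $v=u^s-w_1$, the equation of the curve becomes
\[u^{s^2}-u=w_1^s+\alpha/w_1\,.\]
Adjoin a root $u$ to $\kb(w_1)$. The element $y_0=\theta^su+\theta v$ satisfies $y_0^s-y_0=\theta w_1+\theta^sw_2$, so $y_0+y_0^p+\cdots+y_0^{s/p}$ solves \eqref{eq:AS}. The right-hand sides of \eqref{eq:AS} form a group of order $s^2$, and by \eqref{eq:simple} none of its nonzero elements is $z^p-z$ with $z\in\kb(w_1)$. By Artin--Schreier theory, the solutions generate an extension of degree $s^2$. This proves the first assertion.

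Put $x=uv$ and $\sigma=u^{s+1}+v^{s+1}$. Expanding $w_1w_2=\alpha$ gives $\sigma=x^s+x-\alpha$. As $u^{2(s+1)}-\sigma u^{s+1}+x^{s+1}=0$, the degree of $E_\alpha$ over $\kb(x)$ is at most $|H_\alpha|$. So $\kb(x)$ is the fixed field of $H_\alpha$. Next,
\[w_1^{s+1}=(u^{s^2}-v^s)(u^s-v)=u^{s(s+1)}-xu^{s^2-1}-x^s+v^{s+1}\,.\]
Adding the analogous expression for $w_2^{s+1}$, we obtain
\[w_1^{s+1}+w_2^{s+1}=\sigma^s+\sigma-2x^s-xD_{s-1}(\sigma,x^{s+1})=Q_{s,1,-\alpha}(x)-\alpha^s-\alpha\,.\]
Hence $E_\alpha$ has degree $s^2|H_\alpha|$ over $\kb(t_\alpha)$. Since $V_\alpha\rtimes H_\alpha$ fixes $t_\alpha$, it is the Galois group.
\end{proof}

\begin{lem}
\label{lem:dih}
The polynomial $Q=Q_{s,a,b}$ is of affine type, and a point stabilizer in its geometric monodromy group is dihedral of order $2(s+1)$. The factorisation of $Q(Y)-Q(X)$ into distinct irreducibles over $\kb$ is
\begin{equation}
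\label{eq:factor}
(Y-X)\prod_{\nu^{s-1}=a}\Bigl(D_{s+1}(Y-X-\nu,\;\nu X)-\nu(X^s+aX+b)\Bigr)\,.
\end{equation}
If $k=\F_q$, then $Q$ is exceptional if and only if $a$ is not an $(s-1)$-th power in $\F_q$.
\end{lem}
\begin{proof}
For the statements over $\kb$, we may rescale $X$, $Y$ and $\nu$ by a common factor and use \eqref{eq:scale} to assume that $a=1$. Put $\alpha=-b$. The group $H_\alpha$ acts faithfully on $V_\alpha=\F_{s^2}$ through $\theta\mapsto\zeta\theta$ and $\theta\mapsto\theta^s$. It is irreducible, since $\mu_{s+1}$ generates the field $\F_{s^2}$. By Lemma~\ref{lem:curve}, $G=V_\alpha\rtimes H_\alpha$, which is primitive with socle $V_\alpha$. As $G$ is normal in $A$, the polynomial $Q$ is of affine type.

The orbits of $H_\alpha$ on $\F_{s^2}^\times$ are the sets $\{\theta\mid\theta^{s+1}=\nu\}$ with $\nu\in\F_s^\times$, and each has size $s+1$. With $x=uv$, the root corresponding to such a $\theta$ is
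\[x_\theta=(u+\theta)(v+\theta^s)=x+\theta^su+\theta v+\nu\,.\]
Since $\theta^su\cdot\theta v=\nu x$, we get
\[D_{s+1}(x_\theta-x-\nu,\;\nu x)=(\theta^su)^{s+1}+(\theta v)^{s+1}=\nu(x^s+x+b)\,.\]
This equation for $x_\theta$ is monic of degree $s+1$, so it gives the minimal polynomial of $x_\theta$ over $\kb(x)$. This proves \eqref{eq:factor}.

Now let $a,b\in\F_q^\times$ be arbitrary. The Frobenius automorphism sends the factor indexed by $\nu$ to the one indexed by $\nu^q$, and Lemma~\ref{lem:criterion} gives the last assertion.
\end{proof}

\subsection{Reversed affine polynomials}
Let $T=X^n+\sum_ib_iX^{n-p^i}$ be as in Construction~\ref{con}~$(c)$. Its derivative is
\begin{equation}
\label{eq:revder}
T'(X)=-b_0X^{n-2}\,.
\end{equation}

\begin{lem}
\label{lem:rev}
The polynomial $T$ is of affine type, and its geometric monodromy group is $2$-transitive. If $k=\F_q$, then $T$ is not exceptional.
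\end{lem}
\begin{proof}
The reciprocals of the roots of $T(X)-t$ are the solutions of $tZ^n-\sum_ib_iZ^{p^i}=1$. They form a coset of the additive group $U$ of roots of $tZ^n-\sum_ib_iZ^{p^i}$, and $G$ acts on this coset by affine maps. The reciprocals of the nonzero elements of $U$ are the roots of $\sum_ib_iX^{n-p^i}-t$. This polynomial is irreducible over $\kb(t)$, so $G$ is transitive on $U\setminus\{0\}$. Its degree $n-1$ is coprime to $p$, so its splitting field is tamely ramified at infinity. Therefore $P$ acts trivially on $U$, that is, it consists of translations. As $n$ divides $|P|$, all translations lie in $G$.

Hence $G$ is $2$-transitive with socle $U$, and $T$ is of affine type. Finally, $(T(Y)-T(X))/(Y-X)$ is irreducible over $\kb$ and has coefficients in $k$, so Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:affine}}
\label{sec:proofAffine}

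We return to the notation of Section~\ref{sec:orbitals}. To recover $f$ from its group, we need compatible generators for the extensions in Lemma~\ref{lem:key}.

\begin{lem}
\label{lem:linear}
Suppose that $c>1$. There is an additive $H$-equivariant map $V^*\to E$, $\lambda\mapsto y_\lambda$, such that
\[y_\lambda^v=y_\lambda+\lambda(v)\quad\hbox{for all }v\in V\,,\qquad\sum_{\gamma\in C}y_\lambda^\gamma=0\,.\]
For $\lambda\ne0$, the element $\eta_\lambda=y_\lambda^p-y_\lambda$ of $W$ has a simple pole at each infinite place of $W$ and no other pole.
\end{lem}
\begin{proof}
Put $y_0=0$, and let $\lambda\ne0$. By Lemma~\ref{lem:key} and Section~\ref{sec:ram}, there is $y\in E$ with $y^g=y+\tilde\lambda(g)$ for all $g\in K_\lambda$, such that the only pole of $\eta=y^p-y$ in $E^{K_\lambda}$ is a simple pole at the infinite place. By \eqref{eq:simple}, $y$ is unique up to adding a constant. The infinite places of both $E^{K_\lambda}$ and $W$ have ramification index $c$ over $\kb(t)$. Hence the poles of $\eta$ in $W$ are as stated.

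By Theorem~\ref{thm:orbitals}, $C$ is a transversal of $H_\lambda$ in $H$. So $\sum_{\gamma\in C}\eta^\gamma$ lies in $\kb[t]$, and it has at most simple poles in $W$. As $t$ has poles of order $c>1$, this sum is constant. Thus $\sum_{\gamma\in C}y^\gamma$, which is the trace of $y$ from $E^{H_\lambda}$ to $E^H$, is constant too. Since $c$ is coprime to $p$, exactly one choice of $y$ has trace zero, and we call it $y_\lambda$. Uniqueness gives $y_\lambda^h=y_{\lambda^h}$ for all $h\in H$.

Finally, $z=y_{\lambda+\mu}-y_\lambda-y_\mu$ is fixed by $V$, and $z^p-z$ has no multiple pole in $W$. So $z$ is constant, and summing over $C$ shows that $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
By Lemmas~\ref{lem:sub}, \ref{lem:dih} and~\ref{lem:rev}, the indecomposable polynomials in Construction~\ref{con} are of affine type. The first two lemmas give the point stabilizers for the first two families. For the third, $H$ is transitive on $V\setminus\{0\}$, so $c=n-1$, and Theorem~\ref{thm:groups} shows that $H=\GL_d(r)$ with $d\ge1$.

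Conversely, let $f$ be of affine type. We go through the cases of Theorem~\ref{thm:groups}. In each of them, we first identify $f$ over $\kb$ and then descend to $k$. We repeatedly use that two generators of a rational function field over $\kb$ with the same pole are polynomials of degree $1$ in each other.

\smallskip
\emph{Case $(i)$.} Here $G=I$, and $E$ is rational by Lemma~\ref{lem:key} and Theorem~\ref{thm:orbitals}. Write $E=\kb(z)$, with the pole of $z$ at the infinite place. Then $V$ acts as the translations of $z$ by a subgroup $U$ of $\kb$. After a translation of $z$, the group $C$ acts as multiplication by $\mu_c$, and it preserves $U$. The polynomial $L(X)=\prod_{u\in U}(X-u)$ is additive and commutes with $\mu_c$, so it is as in Construction~\ref{con}~$(a)$. We have $E^H=\kb(z^c)$ and $E^G=\kb(L(z)^c)$. Hence $f$ is equivalent over $\kb$ to $S_{L,c}$.

If $c=1$, then $f-f(0)$ is additive, and we are done. If $c>1$, then by \eqref{eq:subder} the polynomial $f$ has a unique critical value, and exactly one simple point lies above it. Both are fixed by $\Gal(\kb/k)$. Up to equivalence over $k$, we may thus assume that both are $0$ and that $f$ is monic. Then $f(X)=\beta^{-n}S_{L,c}(\beta X)$ for some $\beta\in\kb^\times$, and so $f=S_{L_1,c}$ for a monic rescaling $L_1$ of $L$. As $L_1$ is the unique monic $c$-th root of $f(X^c)$, it lies in $k[X]$.

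\smallskip
\emph{Case $(ii)$.} Fix a nonzero $\lambda\in V^*$. The group $H_\lambda$ is generated by an involution outside $C$. As in the proof of Theorem~\ref{thm:groups}, write $W=\kb(w)$ with the infinite places at $0$ and $\infty$, and scale $w$ so that this involution is $w\mapsto1/w$. By Lemma~\ref{lem:linear}, $\eta_\lambda=\beta(w+1/w)$ for some $\beta\in\kb^\times$. Put $w_1=\beta w$, $w_2=\beta/w$ and $\alpha=\beta^2$.

The $C$-conjugates of $\eta_\lambda$ are the functions $\zeta w_1+\zeta^sw_2$ with $\zeta\in\mu_{s+1}$. Since $\mu_{s+1}$ spans $\F_{s^2}$ additively and $|V^*|=s^2$, we get
\[\{\eta_\mu\mid\mu\in V^*\}=\{\theta w_1+\theta^sw_2\mid\theta\in\F_{s^2}\}\,.\]
No nonzero element of $V$ fixes all the $y_\mu$, so they generate $E$ over $W$. By Lemma~\ref{lem:curve}, we can identify $E$ with $E_\alpha$ over $W$. Then $V=V_\alpha$, and $t$ is a polynomial of degree $1$ in $t_\alpha$.

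Both $H$ and $H_\alpha$ are complements of $V$ in $G$. Their intersections with the normal subgroup $V\rtimes C$ are conjugate, by the Schur--Zassenhaus Theorem. Moreover $\N_G(C)=H$, because $C$ fixes no nonzero vector. So $H_\alpha$ is conjugate to $H$, and some root of $f(X)-t$ generates $\kb(uv)$. Therefore $f$ is equivalent over $\kb$ to $Q_{s,1,-\alpha}$.

By \eqref{eq:expand}, the second highest term of $f$ has degree $s^2-s+1\equiv1\pmod p$. Up to equivalence over $k$, we may thus assume that $f$ is monic, that $f(0)=0$, and that $f$ has no term of degree $s^2-s$. By \eqref{eq:scale},
\[f(X)=Q_{s,a,b}(X+\tau)-Q_{s,a,b}(\tau)\]
for some $a,b\in\kb^\times$ and $\tau\in\kb$. The coefficient of $X^{s^2-s}$ on the right is $-a\tau$, so $\tau=0$ and $f=Q_{s,a,b}$. By \eqref{eq:expand}, $-a$ and $ab$ are coefficients of $f$. Hence $a,b\in k$.

\smallskip
\emph{Case $(iii)$.} The $\eta_\lambda$ form an $H$-invariant additive group of order $n=p^m$. Therefore
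\[\Lambda(Y)=\prod_{\lambda\in V^*}(Y-\eta_\lambda)=\sum_{i=0}^ma_iY^{p^i}\]
with $a_i\in\kb[t]$ and $a_m=1$. At an infinite place of $W$, the pole order of $a_i$ is at most $n-p^i$, with equality for $i=0$, while that of $t$ is $c=n-1$. So $a_1,\ldots,a_m$ are constants, and $a_0$ has degree $1$ in $t$.

The Moore determinant of an $\F_p$-basis of this group is nonzero. Hence there is a unique polynomial $B(Y)=\sum_{i=0}^{m-1}\beta_iY^{p^i}\in E[Y]$ with $B(\eta_\lambda)=y_\lambda$ for all $\lambda$. By uniqueness and equivariance, its coefficients lie in $E^H=\kb(x)$. The polynomial $B(Y)^p-B(Y)-Y$ has degree at most $n$ and vanishes at every $\eta_\lambda$. So it equals $z\Lambda(Y)$ for some $z\in\kb(x)$. Setting $\beta_m=0$, this means that
\[za_0=-\beta_0-1\quad\hbox{and}\quad za_i=\beta_{i-1}^p-\beta_i\quad\hbox{for }1\le i\le m\,.\]
Raising the equation for $za_i$ to the power $p^{m-i}$ and summing over $i$, we obtain
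\[\sum_{i=0}^m(za_i)^{p^{m-i}}=-1\,.\]
In particular, $z\ne0$. Let $\xi$ be the $n$-th root of $1/z$ in an algebraic closure of $E$. Taking $n$-th roots and multiplying by $\xi^n$ gives
\[-a_0=\xi^n+\sum_{i=1}^ma_i^{1/p^i}\,\xi^{n-p^{m-i}}=T(\xi)\,,\]
where $T$ is a reversed affine polynomial over $\kb$. Thus $\xi$ is separable of degree $n$ over $\kb(t)$. It is also purely inseparable over $\kb(x)$, and hence $\kb(\xi)=\kb(x)$. So $f$ is equivalent over $\kb$ to $T$.

By \eqref{eq:revder}, $f'$ has a unique root, which must lie in $k$. Up to equivalence over $k$, we may assume that this root is $0$, that $f(0)=0$, and that $f$ is monic. Then $f(X)=\beta^{-n}T(\beta X)$ for some $\beta\in\kb^\times$, so $f$ is a reversed affine polynomial over $k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proofMain}

We need the trichotomy mentioned in the introduction, whose precise form is as follows.

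\begin{thm}[{\cite{FGS}; see also \cite[Section~1]{GRZ}}]
\label{thm:FGS}
Let $f\in\F_q[X]$ be separable, indecomposable and exceptional, of degree $n$. Then one of the following holds:
\begin{enumerate}[$(a)$]
\item $n$ is a prime different from $p$, and $A$ is solvable;
\item $p\in\{2,3\}$, $n=p^e(p^e-1)/2$ with $e>1$ odd, and the socle of $A$ is $\PSL_2(p^e)$;
\item $f$ is of affine type.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Equivalence over $\F_q$ preserves exceptionality. The polynomial $X^p$ permutes every finite extension of $\F_q$, and the polynomials in $(ii)$ and $(iii)$ are exceptional by Lemmas~\ref{lem:sub} and~\ref{lem:dih}.

Conversely, let $f$ be exceptional. If $f'=0$, then $f$ is a polynomial in $X^p$, and being indecomposable it is equivalent to $X^p$. Otherwise, Theorem~\ref{thm:FGS} applies. The degrees in its parts $(a)$ and $(b)$ are not powers of $p$, so $f$ is of affine type. By Theorem~\ref{thm:affine}, $f$ is equivalent over $\F_q$ to a polynomial from Construction~\ref{con}. Lemma~\ref{lem:rev} excludes the reversed affine polynomials, while Lemmas~\ref{lem:sub} and~\ref{lem:dih} give the conditions in $(ii)$ and $(iii)$.
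\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solv}]
The arithmetic monodromy group of a composition embeds in the iterated wreath product of those of its factors, and these factors are separable and exceptional. So we may assume that $f$ is indecomposable. As $p\ge5$, Theorem~\ref{thm:FGS} shows that $A$ is solvable or $f$ is of affine type. In the latter case, $G/V$ is cyclic or dihedral by Theorems~\ref{thm:main} and~\ref{thm:affine}. The quotient $A/G$ is the Galois group of an extension of finite fields, so it is cyclic. Hence $A$ is solvable.
\end{proof}

Finally, the dihedral and the reversed affine polynomials have primitive geometric monodromy groups. So Theorem~\ref{thm:affine} also shows that a polynomial of affine type over a perfect field $k$ which decomposes over $\kb$ is equivalent over $k$ to a subadditive one.

\end{document}
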